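\documentclass[letterpaper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}
\newcommand{\norm}[1]{\left\lVert#1\right\rVert}
\newcommand{\abs}[1]{\left\lvert#1\right\rvert}
\newcommand{\bbR}{\mathbb R}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newtheorem{thm}{Theorem}[section]
\newtheorem{propn}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{notn}{Notation}

\title{Index and codimension of singularities of the mean curvature flow}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that the index of a shrinker bounds from below the codimension of the set of surfaces whose mean curvature flow develops it at the first singular time. In a generic $k$-parameter family of closed embedded surfaces in $\bbR^3$, every member has $m\le k+1$ singular points at that time. The indices of the corresponding shrinkers, counted modulo spacetime translations, add up to at most $k+1-m$. Neither mean convexity nor a Type~I bound is assumed. We also prove a version in higher dimensions.
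\end{abstract}

\section{Introduction}
Under magnification, a singularity of the mean curvature flow looks like a shrinker, a hypersurface $\Sigma^n\subset\bbR^{n+1}$ with
\[
H=\tfrac12\,x\cdot\nu .
\]
Shrinkers are critical points of the Gaussian area $\int_\Sigma e^{-\abs x^2/4}$, so each has a Morse index $\ind(\Sigma)$. This is at least $n+2$ unless $\Sigma$ is flat, which reflects the freedom to move a singularity in space and time. We call
\[
I(\Sigma)=\ind(\Sigma)-(n+2)
\]
the \emph{reduced index}. It vanishes for round spheres and cylinders, which are the stable singularities of Colding and Minicozzi \cite{cm}.

When $\Sigma$ does not split off a line, $I(\Sigma)$ is the $F$-index introduced by Liu \cite{liu}. He proved that it is at least 3 for every rotationally symmetric shrinker in $\bbR^3$ other than the plane, the sphere and the cylinder. He expected this to mean that such singularities can be perturbed away even under two constraints, and left open the passage from the linear statement to the nonlinear flow. The general expectation is that \emph{a singularity of index $I$ is a phenomenon of codimension at least $I$}.

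In this work we prove this at the first singular time, together with its extension to simultaneous singularities. Let $S^n$ be a closed connected manifold, and $P^k$ a compact manifold, possibly with boundary. A \emph{$k$-parameter family} is a smooth map $\phi:P\times S\to\bbR^{n+1}$ such that each \emph{member} $\phi_p=\phi(p,\cdot)$ is an embedding. A property holds for a \emph{generic} family if it holds on a countable intersection of open dense sets in the $C^\infty$ topology. We call a cylindrical singularity in $\bbR^3$ \emph{degenerate} if the rescaled flow converges to the cylinder exponentially fast. (For the relation of this condition to the usual asymptotic expansion, see \cite{swx}.)

For surfaces, the result is the following.

\begin{thm}\label{thm:3d}
For a generic $k$-parameter family of closed surfaces in $\bbR^3$, the flow of every member has finitely many singular points at its first singular time. If $\Sigma_1,\dots,\Sigma_m$ are the shrinkers at these points, and $m_{\deg}$ of the points are degenerate cylindrical singularities, then
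\[
m+m_{\deg}+\sum_{j=1}^m I(\Sigma_j)\le k+1 .
\]
\end{thm}

In particular, a curve of singularities has infinite codimension. Lower bounds for the index now become restrictions on the flow.

\begin{cor}\label{cor:3d}
For a generic $k$-parameter family in $\bbR^3$, the following hold for every member at its first singular time.
\begin{enumerate}[(i)]
\item The genera of the shrinkers at the singular points add up to at most $3k/2$, whatever the genus of $S$.
\item If $k\le2$, the only rotationally symmetric shrinkers that occur are the sphere and the cylinder. In particular, the Angenent torus does not occur.
\item If $k=1$, the singular set consists of one spherical or cylindrical point, or of two nondegenerate cylindrical points, or of one point whose shrinker has genus one and $F$-index one.
\end{enumerate}
\end{cor}

The main theorem holds in all dimensions, for flows which we call \emph{tame} (Definition~\ref{def:tame}). Roughly, a flow is tame if it is strongly mean convex wherever its curvature is far above the Type~I rate. A singular point \emph{has model $\Sigma$} if the rescaled flow converges with multiplicity one to a smooth shrinker $\Sigma$ of bounded curvature.

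\begin{thm}\label{thm:main}
For a generic $k$-parameter family in $\bbR^{n+1}$ the following holds. If the flow of a member is tame, and $m$ distinct singular points at its first singular time have models $\Sigma_1,\dots,\Sigma_m$, then
\[
m+\sum_{j=1}^m I(\Sigma_j)\le k+1 .
\]
\end{thm}

\begin{cor}\label{cor:nd}
In a generic $k$-parameter family in $\bbR^{n+1}$, every member with $H>0$ has at most $k+1$ singular points at its first singular time. The inequality of Theorem~\ref{thm:main} also holds for every member whose singularities at that time all have smooth, multiplicity one tangent flows that are closed or asymptotically conical.
\end{cor}

Theorem~\ref{thm:main} and Corollary~\ref{cor:nd} are proved in Section~\ref{sec:mainproof}, Theorem~\ref{thm:3d} in Section~\ref{sec:deg}, and Corollary~\ref{cor:3d} in Section~\ref{sec:genus}.

The results concern the first singular time only. We use that the linearized flow has dense range, and we do not prove this for flows that have passed through singularities. In $\bbR^3$ we rely on the structure theory recalled in Theorem~\ref{thm:known}, part of which is so far available only in preprints.

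Much is known about a single generic flow, which is the case $k=0$. Chodosh, Choi, Mantoulidis and Schulze \cite{ccms,ccs}, with the multiplicity one theorem of Bamler and Kleiner \cite{bk}, show that a generic surface in $\bbR^3$ develops only spherical and cylindrical singularities. Sun and Xue \cite{sx} give a dynamical approach to closed and conical singularities. Sz\'ekelyhidi \cite{sze} proves that the necks at the first singular time are generically nondegenerate, and Daniels-Holgate, Hershkovits and Sz\'ekelyhidi \cite{dhs} prove that generic flows have finitely many singularities. Our results are new for $k\ge1$.

Families behave differently from single flows: Chu and Sun \cite{chusun} find one-parameter families in which a singularity of genus one is forced. The one-sided perturbations of \cite{ccms} are governed by the first eigenfunction, so they do not distinguish index one from higher index. Near a closed shrinker one can use invariant manifolds, as in \cite{cmdyn}. We know of no earlier bound on the codimension by the full index for general noncompact shrinkers of the mean curvature flow.

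The idea of the proof is to compare two flows which \emph{both} form the singularity, after aligning their singular points. Their rescalings stay close to $\Sigma$ forever, so their difference should have almost no unstable component. On the other hand, any unstable component can be produced by perturbing the initial surface. This confines the initial data which form the singularity to countably many Lipschitz graphs of the expected codimension.

The difficulty is that $\Sigma$ may be noncompact. Far out, the two flows may be forming other singularities, possibly of Type~II, and need not be graphs over each other. The influence of that region must nevertheless be bounded \emph{linearly} in the distance between the flows. Lemma~\ref{lem:local} gives such a bound for the distance in spacetime. Measuring distance by a shift in time near mean convex singularities is an idea used in \cite{hw}, and a comparison estimate for flows with only spherical and cylindrical singularities appears in \cite{dhs}. We need a shift that varies in space. We obtain it by a sup-convolution over balls of variable radius, a device due to Caffarelli \cite{caf} in free boundary problems.

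\section{Shrinkers}
\subsection{Definition and notation}
We write $H=\operatorname{div}\nu$, so that the flow has velocity $-H\nu$.

\begin{defn}
From now on, a \emph{shrinker} is a smooth, connected, properly embedded hypersurface with $H=\frac12x\cdot\nu$ which has bounded second fundamental form $A$ and is not a hyperplane.
\end{defn}

Shrinkers have polynomial volume growth \cite{dx}.

\begin{notn}$ $
\begin{itemize}
\item $[f]=\int_\Sigma f e^{-\abs x^2/4}$. All Sobolev spaces on $\Sigma$ carry this weight.
\item $\mathcal L=\Delta-\frac12x^T\cdot\nabla$ and $L=\mathcal L+\abs A^2+\frac12$.
\item $Q(f)=[\abs{\nabla f}^2-(\abs A^2+\frac12)f^2]$, and $\ind(\Sigma)$ is the index of $Q$ on $C_c^\infty(\Sigma)$.
\item A \emph{mode of rate $\mu$} is a nonzero $\psi\in L^2$ with $L\psi=\mu\psi$.
\end{itemize}
\end{notn}

We use the following identities from \cite{cm}, where $y\in\bbR^{n+1}$:
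\[
\mathcal L(y\cdot x)=-\tfrac12y\cdot x,\quad \mathcal L\abs x^2=2n-\abs x^2,\quad LH=H,\quad L(y\cdot\nu)=\tfrac12y\cdot\nu .
\]
The second gives $[\abs x^2f^2]\le16[\abs{\nabla f}^2]+4n[f^2]$, so $H^1$ embeds compactly in $L^2$. Since $\Sigma$ is complete and $A$ is bounded, $L$ is essentially self-adjoint on $C_c^\infty$. Its spectrum is therefore discrete and bounded above, and $\ind(\Sigma)$ is the number of independent modes of positive rate.

\subsection{The reduced index}
\begin{propn}\label{prop:index}
Every shrinker has $I(\Sigma)\ge0$, with equality for round spheres and cylinders. If $\Sigma$ does not split off a line, then $I(\Sigma)$ is its $F$-index.
\end{propn}
\begin{proof}
For $f=c+y\cdot x$ we have $Q(f)=-\frac12[c^2]-[\abs A^2f^2]$. This is negative unless $c=0$ and $y=0$, since the open set $\{A\ne0\}$ does not lie in a hyperplane. So $\ind(\Sigma)\ge n+2$. On spheres and cylinders, separation of variables shows that these functions span the modes of positive rate.

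The $F$-index is the index on $C_c^\infty$ of the form
\[
f\mapsto Q(f)+\max_{h,y}\left[2fhH-h^2H^2+fy\cdot\nu-\tfrac12(y\cdot\nu)^2\right];
\]
see \cite{liu}. This equals $Q(f-\Pi f)$, where $\Pi$ is the orthogonal projection onto the span of $H$ and the functions $y\cdot\nu$. That span has dimension $n+2$ when $\Sigma$ does not split off a line.
\end{proof}

\begin{lemma}\label{lem:modes}
Let $J$ be an interval, and let $w$ be a function on $\Sigma\times J$ with $\abs w\le Ce^{\gamma\tau+\abs x}$. Suppose that
\begin{equation}\label{eq:weak}
[w(\tau_2)\psi]-[w(\tau_1)\psi]=\int_{\tau_1}^{\tau_2}[w(\tau)L\psi]\,d\tau
\end{equation}
for all $\psi\in C_c^\infty(\Sigma)$ and $\tau_1,\tau_2\in J$.
\begin{enumerate}[(i)]
\item If $J=\bbR$ and no mode has rate $\gamma$, then $w=0$.
\item If $J=[0,\infty)$, then $w(0)$ is orthogonal to all modes of rate greater than $\gamma$.
\end{enumerate}
\end{lemma}
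\begin{proof}
We have $\norm{w(\tau)}_{L^2}\le Ce^{\gamma\tau}$. Since $C_c^\infty$ is a core for $L$, \eqref{eq:weak} also holds when $\psi$ is a mode, say of rate $\mu$. Then $[w(\tau)\psi]=ce^{\mu\tau}$, and in both cases the growth bound forces $c=0$.
\end{proof}

\subsection{Singularities}
Throughout, $\cM=\{(x,t):x\in M_t,\ 0\le t<T\}$ is the smooth flow of a closed, connected, embedded hypersurface up to its first singular time $T$. We put
\[
r(t)=\sqrt{T-t},\qquad \tau=-\log(T-t).
\]
A point $x_0$ is \emph{singular} if the Gaussian density at $(x_0,T)$ exceeds one.

\begin{defn}
The point $x_0$ has \emph{model} $\Sigma$ if $\tilde M_\tau=(M_t-x_0)/r(t)$ converges to the shrinker $\Sigma$ as $\tau\to\infty$, locally smoothly and with multiplicity one. The convergence has \emph{rate} $\beta>0$ if the graph function of $\tilde M_\tau$ is $O(e^{-\beta\tau})$ on each compact subset of $\Sigma$.
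\end{defn}

To take limits, we continue $\cM$ past $T$ as a unit-regular, cyclic, integral Brakke flow \cite{ilm94,whi09}. A \emph{blow-up limit} is a limit of parabolic magnifications of this flow, with factors tending to infinity and centers that may vary. We will often use the local regularity theorem \cite{whi05}: convergence of such flows is smooth near every point where the limit is smooth with multiplicity one.

\begin{thm}\label{thm:known}
Let $n=2$.
\begin{enumerate}[(i)]
\item \textup{(\cite{bk})} Every blow-up limit with centers at time $T$ is, at almost every negative time, a smooth properly embedded surface of multiplicity one, possibly empty.
\item \textup{(\cite{ilm95,wang,sunwang})} The shrinkers arising as tangent flows at time $T$ have finite genus and finitely many ends, each smoothly asymptotic to a cone or a round cylinder. In particular, they have bounded curvature.
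\item \textup{(\cite{oai})} The tangent flow at each singular point at time $T$ is unique.
\item \textup{(\cite{chh})} A nonempty ancient, unit-regular, cyclic, integral Brakke flow in $\bbR^3$ with entropy at most that of the cylinder is a static plane, a shrinking sphere, a shrinking cylinder, a bowl soliton or an ancient oval.
\end{enumerate}
\end{thm}

By (i)--(iii), every singular point of a flow in $\bbR^3$ has a model.

\begin{rmk}\label{rmk:unique}
For closed, cylindrical and asymptotically conical tangent flows of multiplicity one, uniqueness was proved in all dimensions in \cite{schulze}, \cite{cmuniq} and \cite{cs}, respectively. The preprint \cite{oai} is needed only for the remaining shrinkers with a cylindrical end. Without it, our proof gives the inequality of Theorem~\ref{thm:3d} for the singular points at which the tangent flow is unique.
\end{rmk}

\section{Tame flows}
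\subsection{Definition and notation}
Let $d(y,s)$ be the signed distance from $y$ to $M_s$, positive in the direction of $\nu$. For $X=(x,t)\in\cM$, let $\reg(X)$ be the supremum of those $\lambda\le\min\{\sqrt t,r(t)\}$ for which $d$ is smooth on $B_\lambda(x)\times(t-\lambda^2,t+\lambda^2)$ and satisfies $\abs{\nabla^2d}+\abs{\partial_sd}\le1/\lambda$ there.

Near a point where $H\neq0$, $\cM$ is the graph $t=u(x)$ of the \emph{arrival time}. It satisfies
\begin{equation}\label{eq:arrival}
\abs{\nabla u}=1/\abs H,\qquad \tr_{(\nabla u)^\perp}\nabla^2u=-1,
\end{equation}
and $\abs{\nabla^2u}$ is invariant under parabolic scaling.

\begin{defn}\label{def:tame}
The flow $\cM$ is \emph{tame} if there is a constant $C_1$ such that, for every $\Lambda>0$, there is $\theta\in(0,\frac12)$ with the following property. For each $X=(x,t)\in\cM$ with $t\ge T/2$, writing $r=r(t)$, at least one of the following holds.
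\begin{enumerate}
\item[(A)] $\reg(X)\ge\theta r$.
\item[(B)] For one of the two orientations of the flow, $H\ge\Lambda/r$ and $\abs{\nabla^2u}\le C_1$ at all points of $\cM$ in $B_{4r}(x)\times(t-\theta r^2,t+\theta r^2)$.
\end{enumerate}
\end{defn}

Both alternatives become weaker when $\theta$ decreases. There is no upper bound on the curvature in (B).

\subsection{Classes of tame flows}
\begin{propn}\label{prop:tame}
The flow $\cM$ is tame in each of the following cases:
\begin{enumerate}[(a)]
\item $n=2$;
\item $H>0$ on $M_0$;
\item all tangent flows at singular points at time $T$ are smooth, of multiplicity one, and closed or smoothly asymptotically conical.
\end{enumerate}
\end{propn}
\begin{proof}
Call a sequence $X_i=(x_i,t_i)\in\cM$ with $t_i\ge T/2$ \emph{concentrating} if $\reg(X_i)/r_i\to0$, where $r_i=r(t_i)$. This forces $t_i\to T$.

\emph{Step 1.} We claim that every blow-up limit along a concentrating sequence, at scales $\lambda_i\le r_i$, has the following property.
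\begin{itemize}
\item[$(*)$] It has multiplicity one. It is either a static hyperplane, or a flow of connected convex hypersurfaces with $H>0$ which is smooth until it becomes extinct, if it ever does.
\end{itemize}
In case (b) this is the structure theorem for limit flows of mean convex flows \cite{whi03,hk}.

In the other cases, pass to a subsequence with $x_i\to x_\infty$, and rescale about $(x_\infty,T)$ at the scale $\ell_i=\max\{\abs{x_i-x_\infty},r_i\}$. The flows subconverge to a tangent flow, and the points $X_i$ to a point $Y=(y,s)\ne(0,0)$ of its support, with $s\le0$. If the density at $Y$ were one, local regularity would give $\reg(X_i)\ge cr_i$ for some $c>0$. In case (c) the density is one at every such $Y$, so there are no concentrating sequences. In case (a), Theorem~\ref{thm:known}(i) shows that $s=0$ and $y\neq0$.

A tangent flow at $Y$ is then a blow-up limit of $\cM$. At negative times it is self-similar and invariant under translations along $y$. By Theorem~\ref{thm:known}(i) it is the product of a line and an embedded shrinking curve, hence a plane or a cylinder, of multiplicity one. So the density at $Y$ is at most that of the cylinder. Since $\lambda_i/\ell_i\to0$, the monotonicity formula bounds the entropy of the limit at the scales $\lambda_i$ by this density. Theorem~\ref{thm:known}(iv) gives $(*)$.

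\emph{Step 2.} There are $C_1,\eta>0$ such that
\begin{equation}\label{eq:high}
\abs H\reg(X)\ge1/C_1\quad\text{and}\quad\abs{\nabla^2u}\le C_1
\end{equation}
at every $X=(x,t)\in\cM$ with $t\ge T/2$ and $\reg(X)\le\eta r(t)$.

Otherwise \eqref{eq:high} fails with $C_1=i$ along a concentrating sequence. Rescale about $X_i$ so that $\reg(X_i)=1$. The flows subconverge, smoothly near the origin. The limit is not a static hyperplane, since then $\reg(X_i)\ge2$ for large $i$. By $(*)$ it has $H\ne0$ at the origin. So $H(X_i)$ has a nonzero limit and $\nabla^2u(X_i)$ converges, a contradiction.

\emph{Step 3.} Fix $\Lambda$, and suppose that (A) and (B) both fail at $X_i$ with $\theta_i\to0$. The sequence is concentrating. Rescale so that $X_i=(0,0)$ and $r_i=1$, and pass to a limit of the resulting flows $\cM^i$. By local regularity, the origin is a singular point of the limit. By $(*)$, the limit is smooth for $t<0$ and empty for $t>0$.

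Let $\eta'=\min\{\eta/2,1/(C_1\Lambda)\}$. There is $0<\theta'\le1/(2n+1)$ such that, for large $i$, we have $\reg\le\eta'$ on
\[
K_i=\cM^i\cap\left(\bar B_6\times[-\theta',\theta']\right).
\]
Indeed, otherwise the limit would be nonempty for small $t>0$. By Step~2, $\abs H\ge\Lambda$ and $\abs{\nabla^2u}\le C_1$ on $K_i$.

It remains to determine the sign of $H$. At time $-\theta'$ the convergence is smooth and the limit is connected, so we can orient $\cM^i$ to have $H>0$ on that slice of $K_i$. The set $K_i\cap\{H<0\}$ is compact and relatively open in $K_i$. Suppose that it has a point with $\abs x\le4$. Then $\abs x^2+(2n+1)t$ attains its minimum over this set at a point with $\abs x<6$ and $t>-\theta'$. This is impossible, because $(\partial_t-\Delta)(\abs x^2+(2n+1)t)=1$ along the flow. So (B) holds at $X_i$ with $\theta'>\theta_i$, a contradiction.
\end{proof}

\section{The distance between two flows}
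In this section $\cM$ is tame. For $0\le t<T$ we define the scale-invariant spacetime distance to $\cM$ by
\[
\rho(y,t)=\min\left\{1,\ \inf_{(z,s)\in\cM}\left(\frac{\abs{y-z}^2}{r(t)^2}+\frac{\abs{t-s}^2}{r(t)^4}\right)^{1/2}\right\}.
\]
Note that a small shift in time has a size which is linear in the shift.

\subsection{A local estimate}
\begin{lemma}\label{lem:local}
There are $h_0\in(0,1)$ and $C_2$, depending only on $\cM$, with the following property. Let $3T/4\le t_0<t_1<T$ and $r=r(t_1)$, with $t_1-t_0\le h_0r^2$. Let $\cN=(N_t)_{t_0\le t\le t_1}$ be any smooth flow of closed hypersurfaces, and let $y_1\in N_{t_1}$. Put
\[
a=\sup_{y\in N_{t_0}\cap B_{2r}(y_1)}\rho(y,t_0),\qquad b=\sup_{\cN\cap(B_{2r}(y_1)\times[t_0,t_1])}\rho .
\]
Then
\[
\rho(y_1,t_1)\le C_2a+\frac b{100}.
\]
\end{lemma}
\begin{proof}
The constants are chosen in the following order. Tameness gives $C_1$. At the end of the proof we fix $c=c(n,C_1)\ge1$. Tameness with $\Lambda=4c$ gives $\theta$. Finally, $a_0$ and $h_0$ are chosen so that
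\[
\omega=2a_0+\sqrt{2nh_0}+h_0
\]
is sufficiently small in terms of $n$, $c$ and $\theta$. Taking $C_2\ge1/a_0$, we may assume that $a<a_0$.

Normalize so that $r=1$ and $y_1=0$. Let $\delta$ be the Euclidean distance to $\cM$ in $\bbR^{n+2}$. At times in $[t_0,t_1]$ we have $\frac12\min\{1,\delta\}\le\rho\le\delta$. By comparison with spheres, each point of $N_t$ lies within $\sqrt{2nh_0}$ of $N_{t_0}$. Hence $\delta\le\omega$ on
\[
D=\cN\cap(\bar B_1\times[t_0,t_1]).
\]
Let $a'$ be the maximum of $\delta$ on $D\cap\{t=t_0\}$, and $b'$ its maximum on $D$. Then $a'\le2a$, $b'\le2b$ and $a'\le b'\le\omega$. We may assume $b'>0$.

Choose $X=(x,t_X)\in\cM$ within distance $\omega$ of $(0,t_1)$. Then $t_X\ge T/2$ and $\frac34\le r(t_X)\le\frac43$. Recall that a smooth function $F$ on spacetime satisfies
\begin{equation}\label{eq:heat}
\left(\tfrac{d}{dt}-\Delta_{N_t}\right)F=\partial_tF-\tr_{TN_t}\nabla^2F
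\end{equation}
along $\cN$. We split into two cases.

\medskip\noindent\textbf{Case 1: (A) holds at $X$.}
Let $D'=D\cap\{\abs y\le\theta/4\}$. On the $2\omega$-neighborhood of $D'$, the function $d$ is smooth and $\abs{\nabla^2d}+\abs{\partial_td}\le2/\theta$. So on $D'$ we have $\delta\le\abs d\le(1+2/\theta)\delta$ and $\abs d\abs{\nabla^2d}\le\frac12$.

If $\lambda_j$ are the eigenvalues of $\nabla^2d$, then $\partial_td=\sum\lambda_j/(1-d\lambda_j)$, this being the mean curvature at the nearest point of $M_t$. Hence $\abs{\partial_td-\Delta d}\le2\abs d\abs{\nabla^2d}^2$. Also $\abs{\nabla^2d(\nu_N,\nu_N)}\le\abs{\nabla^2d}\abs{\nabla^Nd}^2$, because $\nabla^2d(\nabla d,\cdot)=0$. By \eqref{eq:heat},
\[
\left(\tfrac d{dt}-\Delta_{N_t}\right)d^2\le4\abs{\nabla^2d}^2d^2+\left(2\abs d\abs{\nabla^2d}-2\right)\abs{\nabla^Nd}^2\le\frac{16}{\theta^2}d^2 .
\]
The function $\abs y^2+2nt$ solves the heat equation on $\cN$, so the maximum principle gives
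\[
e^{-16(t-t_0)/\theta^2}d^2\le\left(1+\frac2\theta\right)^2\left(a'^2+\frac{16b'^2}{\theta^2}\left(\abs y^2+2n(t-t_0)\right)\right)
\]
on $D'$. Thus $\delta(0,t_1)\le C(n,\theta)(a'+\sqrt{h_0}\,b')$, which suffices when $h_0$ is small.

\medskip\noindent\textbf{Case 2: (B) holds at $X$.}
Let $J=[t_X-\theta/2,t_X+\theta/2]$. We have $H\ge2c$ on $\cM\cap(B_3(x)\times J)$. For $y\in B_3(x)$, the function $d(y,\cdot)$ has positive derivative at each of its zeros in $J$, so it has at most one. Let $u(y)$ be this zero. If there is none, let $u(y)=\min J$ when $d(y,\cdot)>0$, and $u(y)=\max J$ when $d(y,\cdot)<0$. Then $u$ is continuous, and it is the arrival time wherever its value is interior to $J$. By \eqref{eq:arrival}, $u$ is Lipschitz with constant $1/(2c)$. Consequently
\[
\delta(y,t)\le\abs{u(y)-t}\le2\delta(y,t)\qquad\text{on }D.
\]

Define
\[
\sigma(y)=5(a'+e^{-7}b')\,e^{7\abs y^2},\qquad\ell(y)=c\,\sigma(y).
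\]
On $\bar B_1$ we have $\abs{\nabla\sigma}+\abs{\nabla^2\sigma}\le C(n)\sigma$ and $\sigma\le10e^7\omega$. For a sign $\iota=\pm1$, consider
\[
\Phi(y,t,\xi)=\iota\big(u(y+\ell(y)\xi)-t\big)-\sigma(y)-\frac{\ell(y)^2\abs\xi^2}{4n},\qquad(y,t)\in D,\ \abs\xi\le1 .
\]
We claim that $\Phi<0$ for both signs. Taking $\xi=0$ then gives $\delta(0,t_1)\le\sigma(0)\le10a+10e^{-7}b$, which proves the lemma since $10e^{-7}<1/100$.

Note that $\abs{u(y+\ell\xi)-u(y)}\le\sigma/2$. Where $t=t_0$ or $\abs y=1$ we have $\abs{u(y)-t}\le2\sigma/5$, and so $\Phi<0$. If the claim fails, $\Phi$ therefore has a maximum at some $(y,t,\xi)$ with $\abs y<1$ and $t>t_0$. Put $z=y+\ell(y)\xi$. Since $\abs{u(z)-t}\le2\omega+\sigma/2$, the value $u(z)$ is interior to $J$. So $u$ is smooth near $z$, satisfies \eqref{eq:arrival}, and has $\abs{\nabla^2u}\le C_1$.

Suppose first that $\abs\xi<1$, so that $y$ and $z$ can be varied independently.
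\begin{itemize}
\item If $\iota=1$, fix $z$. The function $-t'-\sigma(y')-\abs{z-y'}^2/4n$ has a local maximum on $\cN$ at $(y,t)$. By \eqref{eq:heat}, $0\le-1+C(n)\sigma+\frac12$, which is false for small $\omega$.
\item If $\iota=-1$, fix $(y,t)$. The function $-u(z')-\abs{z'-y}^2/4n$ has a local maximum at $z$. So the trace of $-\nabla^2u(z)$ on any hyperplane is at most $\frac12$, contrary to \eqref{eq:arrival}.
\end{itemize}

Hence $\abs\xi=1$. The gradient of $\Phi$ in $\xi$ is a nonnegative multiple of $\xi$, which means that
\[
\iota\nabla u(z)=\alpha\xi,\qquad\frac{\ell(y)}{2n}\le\alpha\le\frac1{2c}.
\]
The lower bound says that the curvature at the contact point is not too large; this is the purpose of the last term of $\Phi$. Put
\[
q=\frac{\ell(y)}\alpha\in(0,2n],\qquad\kappa=-\frac{\iota q}{3n}.
\]
Below, the constants in $O(\cdot)$ depend only on $n$ and $C_1$. At $y$ we have $\sigma=\alpha q/c$ and $\ell=\alpha q=O(q/c)$.

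Let $\Pi$ be the projection onto $\xi^\perp$, and let $\xi(y')$ be the unit vector in the direction of $\xi+\kappa\,\ell(y)^{-1}\Pi(y'-y)$. Set
\[
Z(y')=y'+\ell(y')\xi(y'),\qquad F(y')=\iota u(Z(y'))-\sigma(y')-\frac{\ell(y')^2}{4n}.
\]
Then $F(y')-\iota t'$ has a local maximum on $\cN$ at $(y,t)$. For a unit vector $e$, we compute at $y$ that
\begin{align*}
DZ(e)&=e+\kappa\Pi e+(\nabla\ell\cdot e)\xi,\\
\xi\cdot D^2Z(e,e)&=\nabla^2\ell(e,e)-\kappa^2\abs{\Pi e}^2/\ell .
\end{align*}
It follows that
\begin{align*}
\nabla F&=\alpha\xi+\alpha\nabla\ell-\nabla\sigma-\frac{\ell\nabla\ell}{2n}=\alpha\big(\xi+O(q/c)\big),\\
\nabla^2F(e,e)&=\iota\nabla^2u(z)(e+\kappa\Pi e,e+\kappa\Pi e)-\frac{\kappa^2}q\abs{\Pi e}^2+O(q/c).
\end{align*}
In particular $\nabla^2F=O(1)$. Since $\nabla F$ is normal to $N_t$ at $y$, for large $c$ the hyperplane $T_yN_t$ makes an angle $O(q/c)$ with $\xi^\perp$. Using \eqref{eq:arrival}, we get
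\[
\tr_{T_yN_t}\nabla^2F=-\iota(1+\kappa)^2-\frac{n\kappa^2}q+O(q/c).
\]
At the maximum, \eqref{eq:heat} now gives
\begin{align*}
0\le-\iota-\tr_{T_yN_t}\nabla^2F
&\le2\iota\kappa+\kappa^2+\frac{n\kappa^2}q+O(q/c)\\
&\le-\frac{2q}{3n}+\frac{2q}{9n}+\frac q{9n}+O(q/c)=-\frac q{3n}+O(q/c).
\end{align*}
This is a contradiction once $c=c(n,C_1)$ is large.
\end{proof}

\subsection{Flows with a common singular point}
Fix a metric $\mathbf d$ for the weak topology on the space $\mathcal R$ of Radon measures on $\bbR^{n+1}$; this space is separable. We identify a hypersurface with its area measure.

Suppose that $x_0$ is a singular point of $\cM$ with model $\Sigma$, and rescale all flows about $(x_0,T)$. Let $\tau_i\to\infty$. Let $\cN^i$ be smooth closed flows whose rescalings $\tilde N^i_\tau$ exist for all $\tau\ge\tau_i-1$ and satisfy
\begin{equation}\label{eq:stay}
\sup_{\tau\ge\tau_i-1}\mathbf d(\tilde N^i_\tau,\Sigma)\to0 .
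\end{equation}
By local regularity, $\tilde N^i_{\tau_i+\tau}$ and $\tilde M_{\tau_i+\tau}$ converge to $\Sigma$ locally smoothly, uniformly in $\tau\ge0$. Let $w_i(\cdot,\tau)$ be the difference of their graph functions over $\Sigma$. It is defined on domains which exhaust $\Sigma$.

\begin{propn}\label{prop:slow}
In this situation, let $\epsilon_i>0$. Suppose that $\rho\le C\epsilon_i$ on the slice of $\cN^i$ at $\tau=\tau_i$, and that $w_i(\cdot,0)/\epsilon_i\to f\in C_c^\infty(\Sigma)$ locally uniformly.
\begin{enumerate}[(i)]
\item The function $f$ is orthogonal to all modes of positive rate.
\item Suppose also that the rescalings of $\cM$ and of each $\cN^i$ converge to $\Sigma$ with a rate $\beta>0$ independent of $i$. Then $f$ is orthogonal to the modes of rate zero as well.
\end{enumerate}
\end{propn}
\begin{proof}
Choose $\gamma\ne0$ with $\abs\gamma<1$, so small that no nonzero rate lies in $[-\abs\gamma,\abs\gamma]$. Take $\gamma>0$ in case (i), and $-\beta<\gamma<0$ in case (ii). We must show that $f$ is orthogonal to the modes of rate greater than $\gamma$.

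The two graph functions solve the same quasilinear equation, whose linearization at zero is $\partial_\tau-L$. So $\partial_\tau w_i=L_iw_i$, where the coefficients of the linear operators $L_i$ converge to those of $L$ locally smoothly, uniformly in $\tau\ge0$.

There is also a constant $C_\Sigma$ such that, over any fixed compact subset of $\Sigma$ and for large $i$,
\begin{equation}\label{eq:compare}
\rho\le\abs{w_i}\le C_\Sigma\,\rho\qquad\text{for all }\tau\ge0,
\end{equation}
where $\rho$ is evaluated at the corresponding point of $\cN^i$. The first inequality is clear. For the second, note that at scale $r(t)$ the set $\cM$ is locally $C^1$-close to the spacetime track of the shrinking $\Sigma$. That track has normal $(\nu,H)$ with $H$ bounded, so it is uniformly transverse to $(\nu,0)$.

For $\tau\ge0$ and $x\in\tilde N^i_{\tau_i+\tau}$, put
\[
G_i(x,\tau)=e^{-\gamma\tau-\abs x}\rho .
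\]
Let $h=\log(1+h_0)$ and $0\le\tau<\tau'\le\tau+h$. Since $e^{\abs\gamma h}\le2$ and $2e^2/100<\frac12$, Lemma~\ref{lem:local} gives
\begin{equation}\label{eq:G}
G_i(x,\tau')\le2C_2\exp\left(e^{-(\tau'-\tau)/2}(\abs x+2)-\abs x\right)\max G_i(\cdot,\tau)+\frac12\max_{[\tau,\tau']}G_i .
\end{equation}
This has two consequences. First, $\max_{[\tau,\tau+h]}G_i\le4e^2C_2\max G_i(\cdot,\tau)$, and hence
\begin{equation}\label{eq:crude}
G_i(\cdot,\tau)\le Ce^{C\tau}\epsilon_i .
\end{equation}
Second, take $\tau'-\tau=h$. The exponential factor in \eqref{eq:G} then tends to zero as $\abs x\to\infty$. So there is $R$, independent of $i$, such that a positive maximum of $G_i$ over any time interval $[0,\tau'']$ can only be attained in
\[
\{\tau\le h\}\cup\{\abs x\le R\}.
\]

For fixed large $i$, the function $G_i$ tends to zero on $\{\abs x\le R\}$ as $\tau\to\infty$. In case (i) this holds because $\rho\le1$. In case (ii) it holds because $\rho=O(e^{-\beta\tau})$ there. Hence $m_i=\sup G_i$ is finite, and is attained at some $(x_i,s_i)$.

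We claim that $m_i/\epsilon_i$ is bounded. If not, pass to a subsequence along which it tends to infinity. By \eqref{eq:crude} we have $s_i\to\infty$, and so $\abs{x_i}\le R$. By \eqref{eq:compare} and interior estimates, the functions
\[
\frac{w_i(\cdot,s_i+\tau)}{m_ie^{\gamma s_i}}
\]
subconverge locally smoothly to a solution $w$ of $\partial_\tau w=Lw$ on $\Sigma\times\bbR$, with $\abs w\le C_\Sigma e^{\gamma\tau+\abs x}$. The first inequality of \eqref{eq:compare}, applied at $(x_i,s_i)$, shows that $w\ne0$. This contradicts Lemma~\ref{lem:modes}(i).

It follows that $w_i/\epsilon_i$ is locally bounded on $\Sigma\times[0,\infty)$. It subconverges pointwise to a function $w$ with $w(0)=f$ and $\abs w\le Ce^{\gamma\tau+\abs x}$. For $\psi\in C_c^\infty$ we have $\frac d{d\tau}[w_i\psi]=[w_iL_i^*\psi]$. By dominated convergence, $w$ satisfies \eqref{eq:weak} on $[0,\infty)$, and Lemma~\ref{lem:modes}(ii) finishes the proof.
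\end{proof}

\section{Generic families}
\subsection{Perturbing the initial hypersurface}
Let $\mathbb E=C^\infty(S,\bbR^{n+1})$, equipped with the $C^4$ norm. Let $\cM$ be the flow of an embedding $a\in\mathbb E$. For $v\in\mathbb E$ and $0<t<T$, let $J_tv$ be the value at time $t$ of the solution of
\[
\partial_tw=\Delta w+\abs A^2w
\]
on $\cM$ with initial value $v\cdot\nu$.

\begin{lemma}\label{lem:dense}$ $
\begin{enumerate}[(i)]
\item Suppose that $\epsilon_i\to0$ and $(a_i-a)/\epsilon_i\to v$ in $\mathbb E$. Then the flows of $a_i$ converge smoothly to $\cM$ near time $t$. At time $t$ they are normal graphs over $M_t$ of functions $\epsilon_iJ_tv+o(\epsilon_i)$, with the error measured in $C^0$.
\item The range of $J_t$ is dense in $C^0(M_t)$.
\end{enumerate}
\end{lemma}
\begin{proof}
The image of $a_i$ is a normal graph over $M_0$ of a function $\epsilon_iv\cdot\nu+o(\epsilon_i)$, with the error measured in $C^{2,\alpha}$. So (i) follows from the differentiable dependence of solutions of a quasilinear parabolic equation on their initial values.

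Part (ii) is the classical duality argument of Lions. Suppose that a signed measure on $M_t$ annihilates the range. Solve the adjoint equation backwards in time, starting from this measure. The solution is smooth on $[0,t)$ and vanishes at time $0$. By backward uniqueness for parabolic equations with smooth coefficients on a closed manifold, it vanishes on $[0,t)$. So the measure is zero.
\end{proof}

Fix positive integers $m$ and $N$. Let $\mathcal Z=\mathcal Z(m,N)$ be the set of all
\[
z=(a,T,x_1,\dots,x_m)\in\mathbb E\times\bbR^{1+m(n+1)}
\]
such that
\begin{itemize}
\item $a$ is an embedding whose flow is tame and has first singular time $T$;
\item the $x_j$ are distinct singular points with models $\Sigma_j$, and $\sum_j\ind(\Sigma_j)\ge N$.
\end{itemize}
We regard $\mathbb E$ as a subspace of the product, and give the product the sum norm.

To each $z$ and $j$ we attach the continuous curve $\Gamma_j:[0,1]\to\mathcal R$ given by
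\[
\Gamma_j(\lambda)=\frac{M_{(1-\lambda^2)T}-x_j}{\lambda\sqrt T}\quad(\lambda>0),\qquad\Gamma_j(0)=\Sigma_j .
\]
The \emph{fine distance} between $z,z'\in\mathcal Z$ is
\[
\norm{z-z'}+\sum_j\sup_\lambda\mathbf d\big(\Gamma_j(\lambda),\Gamma_j'(\lambda)\big).
\]
Since $\mathbb E$ and $C([0,1];\mathcal R)$ are separable, $\mathcal Z$ is separable in this distance. Passing to the fine distance is what will give us the hypothesis \eqref{eq:stay}.

\begin{lemma}\label{lem:cone}
For each $z\in\mathcal Z$ there is an $N$-dimensional subspace $V\subset\mathbb E$ with the following property. If $z_i\in\mathcal Z$ converge to $z$ in the fine distance and $\epsilon_i\downarrow0$, then $(z_i-z)/\epsilon_i$ does not converge to a nonzero element of $V$.
\end{lemma}
\begin{proof}
Choose $E_j\subset C_c^\infty(\Sigma_j)$ of dimension $\ind(\Sigma_j)$, such that no nonzero element of $E_j$ is orthogonal to all modes of positive rate. Let $E$ be an $N$-dimensional subspace of $\bigoplus_jE_j$, with some norm.

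For $t$ close to $T$, the hypersurface $(M_t-x_j)/r(t)$ contains a normal graph over a neighborhood of the supports of the functions in $E_j$. The corresponding $m$ pieces of $M_t$ are disjoint. For $f=(f_1,\dots,f_m)\in E$, let $f^t$ be the function on $M_t$ which equals $r(t)f_j$ on the $j$-th piece, under the graph identification, and vanishes elsewhere. Applying Lemma~\ref{lem:dense}(ii) to a basis of $E$, we find a linear map $v_t:E\to\mathbb E$ with
\begin{equation}\label{eq:approx}
\norm{J_tv_t(f)-f^t}_{C^0}\le r(t)^2\norm f .
\end{equation}
For $t$ close to $T$ this map is injective. We claim that $V=v_t(E)$ works for some such $t$.

Suppose not, and take $t_l\uparrow T$. For each $l$ there are a unit vector $f^l\in E$, and sequences $z_i\to z$ and $\epsilon_i$ as in the statement, with
\[
(z_i-z)/\epsilon_i\to v_{t_l}(f^l).
\]
After passing to a subsequence, $f^l\to f\neq0$. Fix $j$ with $f_j\ne0$.

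For the moment fix $l$, and write $z_i=(a_i,T_i,x^i_1,\dots,x^i_m)$. Translate the flow of $a_i$ in spacetime so that $(x^i_j,T_i)$ moves to $(x_j,T)$. This translation has size $o(\epsilon_i)$. The translated flow is smooth until time $T$. By Lemma~\ref{lem:dense}(i), at time $t_l$ it is the normal graph over $M_{t_l}$ of
\begin{equation}\label{eq:graph}
\epsilon_iJ_{t_l}v_{t_l}(f^l)+o(\epsilon_i).
\end{equation}
Its rescalings about $(x_j,T)$ trace out the $j$-th curve attached to $z_i$, and these curves converge uniformly to $\Gamma_j$.

Now choose $i=i(l)$ sufficiently large. Call the translated flow $\cN^l$, write $\epsilon^l=\epsilon_{i(l)}$, and let $\tau_l=-\log(T-t_l)$. The flows $\cN^l$ satisfy \eqref{eq:stay} with $\Sigma=\Sigma_j$. By \eqref{eq:approx} and \eqref{eq:graph}, we have $\rho\le C\epsilon^l$ on the slice at $\tau_l$.

Moreover, $w_l(\cdot,0)/\epsilon^l\to f_j$ locally uniformly. Indeed, to first order, passing from a normal graph over $\tilde M_{\tau_l}$ to a difference of graphs over $\Sigma_j$ divides by the inner product of the two normals, and this inner product tends to one.

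By Proposition~\ref{prop:slow}(i), $f_j$ is orthogonal to all modes of positive rate. This contradicts the choice of $E_j$.
\end{proof}

The next statement says that $\mathcal Z$ lies in countably many Lipschitz graphs of codimension $N$. It follows from the lemma as in the usual cone criterion for rectifiability.

\begin{thm}\label{thm:graphs}
The set $\mathcal Z$ is a countable union of bounded sets $\mathcal Z_l$. For each $l$ there are an $N$-dimensional subspace $V_l\subset\mathbb E$ and $\kappa_l>0$ such that
\begin{equation}\label{eq:lip}
\dist(z-z',V_l)\ge\kappa_l\norm{z-z'}\qquad\text{for all }z,z'\in\mathcal Z_l .
\end{equation}
\end{thm}
\begin{proof}
Let $z\in\mathcal Z$, and take $V$ from Lemma~\ref{lem:cone}. The unit sphere of $V$ is compact. So there is $\kappa>0$ such that
\[
\dist(z'-z,V)\ge\kappa\norm{z'-z}
\]
for all $z'\in\mathcal Z$ within fine distance $\kappa$ of $z$. After decreasing $\kappa$ and moving $V$ slightly, we may assume that $\kappa$ is rational and that $V$ is spanned by elements of a fixed countable dense subset of $\mathbb E$.

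Group the points of $\mathcal Z$ according to the pair $(V,\kappa)$. By separability, each of these countably many groups is a countable union of sets of fine diameter less than $\kappa$. These are the sets $\mathcal Z_l$.
\end{proof}

\subsection{Proof of the main theorem}\label{sec:mainproof}
\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $m$. Let $B=\bbR^{1+m(n+1)}$ and $N=k+\dim B+1$, and take the sets $\mathcal Z_l$ from Theorem~\ref{thm:graphs}. Inequality \eqref{eq:lip} also holds on the closure $\bar{\mathcal Z}_l$. Since this closure is bounded and $B$ is finite-dimensional, its projection $F_l$ to $\mathbb E$ is closed. As $P$ is compact, the families with no member in $F_l$ form an open set. We show that this set is dense.

Let $\phi$ be any family. Consider all triples $(p,b,v)\in P\times B\times V_l$ with $z=(\phi_p+v,b)\in\bar{\mathcal Z}_l$. For two such triples, \eqref{eq:lip} gives
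\[
\kappa_l\norm{z-z'}\le\norm{\phi_p-\phi_{p'}}+\abs{b-b'},
\]
and therefore
\[
\norm{v-v'}\le(1+\kappa_l^{-1})\left(\norm{\phi_p-\phi_{p'}}+\abs{b-b'}\right).
\]
So $v$ is a Lipschitz function of $(p,b)$, defined on a subset of a manifold of dimension $N-1$. Its image has measure zero in $V_l$. Hence there are arbitrarily small $v\in V_l$ for which the family $\phi+v$ has no member in $F_l$. Since $V_l$ is finite-dimensional, these $v$ are also small in $C^\infty$.

Intersect these open dense sets over all $l$ and $m$. For a family in the intersection, any points as in the statement satisfy
\[
\sum_{j=1}^m\ind(\Sigma_j)\le k+1+m(n+1).
\]
Subtracting $m(n+1)$ from both sides gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nd}]
In both cases the flow is tame by Proposition~\ref{prop:tame}. When $H>0$, the tangent flows are round spheres or cylinders of multiplicity one \cite{whi03,hk}. So in both cases every singular point has a model, by Remark~\ref{rmk:unique}. Now apply Theorem~\ref{thm:main} and Proposition~\ref{prop:index}.
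\end{proof}

\subsection{Degenerate necks}\label{sec:deg}
\begin{proof}[Proof of Theorem~\ref{thm:3d}]
In $\bbR^3$ every flow is tame and every singular point has a model. Theorem~\ref{thm:main} applies to any finite set of singular points, and $I\ge0$. So there are at most $k+1$ singular points, and the inequality holds without the term $m_{\deg}$.

To obtain this term, we repeat the argument using the modes of rate zero. On $S^1(\sqrt2)\times\bbR$, the rates are $1-\frac12i^2-\frac12j$ for integers $i,j\ge0$, where a pair with $i\ge1$ is counted twice. So there are four independent modes of positive rate, and three of rate zero.

Fix $m'\le m$ and a rational $\beta>0$. In the definition of $\mathcal Z$, require also that $x_1,\dots,x_{m'}$ be cylindrical points at which the convergence has rate $\beta$. Add to the tuple $z$ unit vectors $e_1,\dots,e_{m'}\in\bbR^3$ along their axes, and replace the index condition by
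\[
\sum_j\ind(\Sigma_j)+3m'\ge N.
\]

Lemma~\ref{lem:cone} remains true, with two changes in its proof for $j\le m'$. First, take $E_j$ of dimension seven, with no nonzero element orthogonal to all modes of nonnegative rate. Second, after translating the flow of $a_i$, rotate it about $x_j$ so that its axis $e_j^i$ moves to $e_j$. The angle is $o(\epsilon_i)$, so \eqref{eq:graph} and \eqref{eq:stay} still hold. The rescalings of $\cN^l$ now converge to the same cylinder as those of $\cM$, with rate $\beta$. Proposition~\ref{prop:slow}(ii) gives the contradiction.

Theorem~\ref{thm:graphs} and the proof of Theorem~\ref{thm:main} then apply unchanged, with $B=\bbR^{1+3m}\times(S^2)^{m'}$. Intersect also over $m'$ and $\beta$. For a generic family we obtain
\[
\sum_{j=1}^m\ind(\Sigma_j)+3m_{\deg}\le k+1+3m+2m_{\deg},
\]
which is the stated inequality.
\end{proof}

\section{Genus}\label{sec:genus}
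To pass from the index to the topology of the singularities, we need one more estimate. Its proof is the harmonic form method of Ros \cite{ros}, which Impera, Rimoldi and Savo \cite{irs} applied to shrinkers. We include it because the case $k=1$ depends on the additive constant.

\begin{propn}\label{prop:genus}
A shrinker $\Sigma\subset\bbR^3$ of genus $g$ has $I(\Sigma)\ge2g/3$.
\end{propn}
\begin{proof}
We may assume $g\ge1$, so that $\Sigma$ does not split off a line. Take $2g$ closed, compactly supported one-forms with nondegenerate intersection pairing. Project them orthogonally away from the $L^2$-closure of $dC_c^\infty$. The resulting forms are closed, and coclosed for the Gaussian weight, hence smooth. They are independent, because the projection does not change their pairings with the original forms. Let $\mathcal H$ be the $2g$-dimensional span of the dual vector fields.

On a shrinker, $\operatorname{Ric}+\nabla^2(\abs x^2/4)=\frac12-A^2$, which is bounded. So the weighted Bochner formula and a cutoff argument give
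\[
[\abs{\nabla Y}^2]=\left[\abs{AY}^2-\tfrac12\abs Y^2\right]\qquad\text{for }Y\in\mathcal H .
\]
The map $W=\nu\times Y:\Sigma\to\bbR^3$ satisfies $\abs{dW}^2=\abs{\nabla Y}^2+\abs{AW}^2$, and we have $\abs{AY}^2+\abs{AW}^2=\abs A^2\abs Y^2$. Hence its components satisfy
\begin{equation}\label{eq:W}
\sum_{i=1}^3Q(W_i)=-\sum_{i=1}^3[W_i^2].
\end{equation}

The functions $y\cdot\nu$ give three independent modes of rate $\frac12$. So the space spanned by the modes of rate at least $1$ that are orthogonal to $H$ has dimension at most $I(\Sigma)$. If $2g>3I(\Sigma)$, there is $Y\ne0$ for which each $W_i$ is orthogonal to this space. Then $Q(W_i)\ge-[W_i^2]$, with equality only if $W_i$ is a multiple of $H$. By \eqref{eq:W}, $W=Hy$ for some vector $y\ne0$.

Since $W$ is tangent to $\Sigma$, we get $H\,(y\cdot\nu)\equiv0$. By analyticity, $H\equiv0$ or $y\cdot\nu\equiv0$, and neither is possible.
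\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:3d}]
Theorem~\ref{thm:3d} gives $\sum_jI(\Sigma_j)\le k$. Part (i) follows from Proposition~\ref{prop:genus}. Part (ii) follows from Proposition~\ref{prop:index} and Theorem~1.1 of \cite{liu}, quoted in the introduction.

For (iii), recall Brendle's theorem \cite{brendle} that the only non-flat properly embedded shrinkers of genus zero in $\bbR^3$ are the sphere and the cylinder. With Proposition~\ref{prop:genus}, this shows that these are the only shrinkers with $I=0$, and that a shrinker with $I=1$ has genus one. A connected surface with a spherical singularity has no other singular point. The list now follows from $m+m_{\deg}+\sum_jI(\Sigma_j)\le2$.
\end{proof}

\begin{thebibliography}{CCMS24}
\bibitem[BK23]{bk} R.~Bamler and B.~Kleiner. On the multiplicity one conjecture for mean curvature flows of surfaces. arXiv:2312.02106.
\bibitem[Bre16]{brendle} S.~Brendle. Embedded self-similar shrinkers of genus 0. \emph{Ann. of Math.} 183, 2016.
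\bibitem[Caf87]{caf} L.~Caffarelli. A Harnack inequality approach to the regularity of free boundaries, I. \emph{Rev. Mat. Iberoamericana} 3, 1987.
\bibitem[CCMS24]{ccms} O.~Chodosh, K.~Choi, C.~Mantoulidis and F.~Schulze. Mean curvature flow with generic initial data. \emph{Invent. Math.} 237, 2024.
\bibitem[CCS23]{ccs} O.~Chodosh, K.~Choi and F.~Schulze. Mean curvature flow with generic initial data II. arXiv:2302.08409.
\bibitem[CHH22]{chh} K.~Choi, R.~Haslhofer and O.~Hershkovits. Ancient low-entropy flows, mean-convex neighborhoods, and uniqueness. \emph{Acta Math.} 228, 2022.
\bibitem[CM12]{cm} T.~H. Colding and W.~P. Minicozzi II. Generic mean curvature flow I: generic singularities. \emph{Ann. of Math.} 175, 2012.
\bibitem[CM15]{cmuniq} T.~H. Colding and W.~P. Minicozzi II. Uniqueness of blowups and \L ojasiewicz inequalities. \emph{Ann. of Math.} 182, 2015.
\bibitem[CM19]{cmdyn} T.~H. Colding and W.~P. Minicozzi II. Dynamics of closed singularities. \emph{Ann. Inst. Fourier} 69, 2019.
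\bibitem[CS21]{cs} O.~Chodosh and F.~Schulze. Uniqueness of asymptotically conical tangent flows. \emph{Duke Math. J.} 170, 2021.
\bibitem[CS23]{chusun} A.~C.-P. Chu and A.~Sun. Genus one singularities in mean curvature flow. arXiv:2308.05923.
\bibitem[DHS26]{dhs} J.~M. Daniels-Holgate, O.~Hershkovits and G.~Sz\'ekelyhidi. Generic mean curvature flow has finitely many singularities. arXiv:2610.12763.
\bibitem[DX13]{dx} Q.~Ding and Y.~L. Xin. Volume growth, eigenvalue and compactness for self-shrinkers. \emph{Asian J. Math.} 17, 2013.
\bibitem[HK17]{hk} R.~Haslhofer and B.~Kleiner. Mean curvature flow of mean convex hypersurfaces. \emph{Comm. Pure Appl. Math.} 70, 2017.
\bibitem[HW20]{hw} O.~Hershkovits and B.~White. Nonfattening of mean curvature flow at singularities of mean convex type. \emph{Comm. Pure Appl. Math.} 73, 2020.
\bibitem[Ilm94]{ilm94} T.~Ilmanen. Elliptic regularization and partial regularity for motion by mean curvature. \emph{Mem. Amer. Math. Soc.} 108, 1994.
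\bibitem[Ilm95]{ilm95} T.~Ilmanen. Singularities of mean curvature flow of surfaces. Preprint, 1995; arXiv:2601.21133.
\bibitem[IRS20]{irs} D.~Impera, M.~Rimoldi and A.~Savo. Index and first Betti number of $f$-minimal hypersurfaces and self-shrinkers. \emph{Rev. Mat. Iberoam.} 36, 2020.
\bibitem[Liu16]{liu} Z.~H. Liu. The index of shrinkers of the mean curvature flow. arXiv preprint, March 2016.
\bibitem[Ope26]{oai} OpenAI. Uniqueness of tangent flows at the first singular time of embedded surface mean-curvature flow. Preprint, github.com/openai/math, September 2026.
\bibitem[Ros06]{ros} A.~Ros. One-sided complete stable minimal surfaces. \emph{J. Differential Geom.} 74, 2006.
\bibitem[Sch14]{schulze} F.~Schulze. Uniqueness of compact tangent flows in mean curvature flow. \emph{J. Reine Angew. Math.} 690, 2014.
\bibitem[SW18]{sunwang} A.~Sun and Z.~Wang. Compactness of self-shrinkers in $\bbR^3$ with fixed genus. arXiv:1811.05387.
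\bibitem[SWX25]{swx} A.~Sun, Z.~Wang and J.~Xue. Regularity of cylindrical singular sets of mean curvature flow. Preprint, 2025.
\bibitem[SX21]{sx} A.~Sun and J.~Xue. Initial perturbation of the mean curvature flow for closed limit shrinker, and its sequel for asymptotically conical limit shrinkers. Preprints, 2021.
\bibitem[Sz\'e26]{sze} G.~Sz\'ekelyhidi. Nondegenerate neck pinches along the mean curvature flow. arXiv:2603.11022.
\bibitem[Wan16]{wang} L.~Wang. Geometry of two-dimensional self-shrinkers. arXiv:1610.04904.
\bibitem[Whi03]{whi03} B.~White. The nature of singularities in mean curvature flow of mean-convex sets. \emph{J. Amer. Math. Soc.} 16, 2003.
\bibitem[Whi05]{whi05} B.~White. A local regularity theorem for mean curvature flow. \emph{Ann. of Math.} 161, 2005.
\bibitem[Whi09]{whi09} B.~White. Currents and flat chains associated to varifolds, with an application to mean curvature flow. \emph{Duke Math. J.} 148, 2009.
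\end{thebibliography}
\end{document}
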